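\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\Sat}{\mathrm{Sat}}
\newcommand{\Lt}{\mathrm{Lt}}
\newcommand{\Gt}{\mathrm{Gt}}
\newcommand{\Le}{\mathrm{Le}}
\newcommand{\Eq}{\mathrm{Eq}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\KP}{\mathsf{KP}}
\newcommand{\HP}{\mathsf{HP}}
\newcommand{\sfZ}{\mathsf{Z}}
\newcommand{\sfT}{\mathsf{T}}
\newcommand{\PCA}{\Pi^1_3\text{-}\mathsf{CA}_0}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\frakA}{\mathfrak{A}}
\newcommand{\cut}{\mathord{\restriction}}

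\title[Functorial truth and Harrington's theorem]{Functorial truth and Harrington's theorem in second-order arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The terms of the constructible hierarchy vary functorially with their ordinal parameters. A dilator along which truth is also functorial exists exactly when $0^\sharp$ does. Harrington derived the existence of $0^\sharp$ from analytic determinacy, and Cheng and Schindler showed that the last step of his proof fails in second- and third-order arithmetic. We prove that the theorem itself holds in second-order arithmetic: over $\PCA$, lightface analytic determinacy, lightface analytic Turing determinacy, and the existence of $0^\sharp$ are equivalent. The proof extracts indiscernibles directly from Steel forcing by means of finite templates.
\end{abstract}

\maketitle

\section{Introduction}

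Girard's $\Pi^1_2$-logic \cite{Girard} studies constructions on ordinals that commute with increasing maps. Freund \cite{Freund} showed that the terms of the constructible hierarchy form such a construction. Jeon \cite{Jeon} made the operator-controlled analysis of $\KP$ functorial as well, by replacing ordinal parameters with finite templates, and recovered Girard's boundedness theorem from it. In these works an increasing map transports terms and derivations, but it need not preserve truth in $L$. A dilator along which truth is preserved amounts to a system of indiscernibles for $L$, that is, to $0^\sharp$. (See \cite{AFRW} for other connections between sharps and dilators.)

By theorems of Martin \cite{Martin70} and Harrington \cite{Harrington}, $0^\sharp$ exists if and only if every lightface $\Sigma^1_1$ game is determined. Both sides of this equivalence are statements of second-order arithmetic $\sfZ_2$, but Harrington's proof does not take place in $\sfZ_2$. It first derives \emph{Harrington's principle} $\HP$, which says that for some real $x$ every $x$-admissible ordinal is a cardinal of $L$. It then obtains $0^\sharp$ from $\HP$ by an argument of Silver that uses uncountable cardinals. Sami's proof \cite{Sami} passes through the same principle.

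Cheng and Schindler \cite{ChengSchindler} showed that the second step really needs higher types. They proved that $\sfZ_2+\HP$ is equiconsistent with $\ZFC$, that $\sfZ_3+\HP$ is equiconsistent with a remarkable cardinal, and that $\sfZ_4+\HP$ proves that $0^\sharp$ exists. The boldface form of the Martin--Harrington theorem is provable in $\sfZ_2$, but it was left open whether $\sfZ_2$ proves Harrington's theorem itself; see \cite{Cheng}.

The present paper answers this question positively. Let $\Sat$ be the class of finite sequences $(\ulcorner\phi\urcorner,a_0,\dots,a_{k-1},\theta)$ of ordinals such that $a_0,\dots,a_{k-1}<\theta$ and $L_\theta\vDash\phi(a_0,\dots,a_{k-1})$.

\begin{theorem}\label{thm:main}
Over $\PCA$, the following are equivalent.
\begin{enumerate}
\item Every lightface $\Sigma^1_1$ game on $\omega$ is determined.
\item Every lightface $\Sigma^1_1$ set of reals that is closed under Turing equivalence contains a cone or is disjoint from a cone.
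\item There is a real $x$ such that, whenever $z\ge_T x$ and $\omega\le\beta<\omega_1^z$, the real $z$ computes a copy of $(\beta,<,\Sat\cap\beta^{<\omega})$.
\item $0^\sharp$ exists.
\item There is a countable dilator $D$ such that $D(\alpha)\ge\alpha$ for all $\alpha$, and $D(f)$ preserves $\Sat$ and its complement for every increasing $f\colon\alpha\to\beta$.
\end{enumerate}
\end{theorem}

The new implication is from (3) to (4). The others adapt familiar arguments, which we include to show that they are available in our metatheory. The new implication is a case of Theorem~\ref{thm:indisc}, which does not mention $L$: every $\Delta_1$ relation on the ordinals that can be computed in the manner of (3) has a closed unbounded class of indiscernibles.

Like Harrington, we use Steel's forcing with tagged trees and its retagging lemma \cite{Steel}. Harrington uses the lemma to place the constructible subsets of an ordinal $\xi$ in the next $x$-admissible set. We apply it to the statement that a given natural number represents $\xi$ itself in the computed copy, and we observe that only the tags below $\xi+\omega\cdot3$ matter. Writing a formal symbol $\Omega$ for $\xi$ turns a condition that forces this statement into a finite template. The assertion that the template works at $\xi$ is then a $\Pi_2$ statement about the ordinals below $\xi$, and it is the same statement for every $\xi$. By reflection, one template works on a closed unbounded class. Stacking $k$ templates gives indiscernibility for $k$-tuples. The use of templates was suggested by \cite{Jeon}, although we do not need the cut elimination proved there.

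We do not determine the weakest base theory for Theorem~\ref{thm:main}. In particular, we do not know whether $\Pi^1_2\text{-}\mathsf{CA}_0$ suffices.

\section{Preliminaries}

This section fixes the metatheory and recalls dilators and sharps. We refer to \cite{Sacks} for hyperarithmetic theory. The letter $\omega_1^z$ denotes the least ordinal that is not the order type of a $z$-recursive well-order.

\subsection{The metatheory}
Simpson's theory $\mathsf{ATR}_0^{\mathrm{set}}$ is the set-theoretic counterpart of $\mathsf{ATR}_0$. It asserts, among other things, that every set is countable and that every well-founded relation has a transitive collapse. Let $\sfT$ be $\mathsf{ATR}_0^{\mathrm{set}}$ together with the following axiom:
\begin{equation*}
\text{Every set belongs to a transitive set $M$ such that $M\prec_{\Sigma_2}V$.}
\end{equation*}
This axiom yields $\Sigma_2$-Separation and $\Sigma_1$-Collection, so definitions by $\Sigma_1$-recursion are available. Every such $M$ is admissible.

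\begin{proposition}[{\cite[Chapter VII]{Simpson}}]\label{prop:conservation}
Every $\Pi^1_4$ sentence provable in $\sfT$ is provable in $\PCA$.
\end{proposition}
\begin{proof}
Coding sets by well-founded trees interprets $\mathsf{ATR}_0^{\mathrm{set}}$ in $\mathsf{ATR}_0$ and translates $\Sigma_2$ formulas into $\Sigma^1_3$ formulas \cite[\S VII.3]{Simpson}. Strong $\Sigma^1_3\text{-}\mathsf{DC}_0$ proves that every real belongs to a countable coded $\beta_3$-model \cite[\S VII.7]{Simpson}. The sets coded in such a model form a transitive $M\prec_{\Sigma_2}V$. Finally, strong $\Sigma^1_3\text{-}\mathsf{DC}_0$ is $\Pi^1_4$-conservative over $\PCA$ \cite[\S VII.6]{Simpson}.
\end{proof}

\emph{From now on we work in $\sfT$.} A reader who is not concerned with the formalization may take $V$ to be the collection of hereditarily countable sets.

\subsection{Dilators}
A \emph{dilator} is a functor $D$ on linear orders and increasing maps that preserves well-orders and has natural finite supports. The last condition means that there are natural maps $\operatorname{supp}_X\colon D(X)\to[X]^{<\omega}$ such that $d\in\operatorname{ran}D(f)$ whenever $f\colon Y\to X$ and $\operatorname{supp}_X(d)\subseteq\operatorname{ran}f$. A dilator is determined by its restriction to finite orders, so it is coded by a real. This code and a presentation of $X$ together compute a presentation of $D(X)$. For an ordinal $\alpha$, we identify $D(\alpha)$ with its order type.

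\subsection{Sharps}
Let $\ZFC^-$ be $\ZFC$ without Power Set, formulated with Collection. An \emph{EM set} is a complete consistent extension $\Sigma$ of $\ZFC^-+V{=}L$, in the language with constants $c_0,c_1,\dots$, which states that the constants form an increasing sequence of indiscernible ordinals. For an infinite linear order $I$, let $\calM(\Sigma,I)$ be the corresponding model generated by indiscernibles indexed by $I$ under the canonical Skolem functions. An increasing map $I\to J$ induces an elementary embedding $\calM(\Sigma,I)\to\calM(\Sigma,J)$.

\begin{definition}
We say that \emph{$0^\sharp$ exists} if there is an EM set $\Sigma$ with the following properties, where $t$ ranges over ordinal-valued Skolem terms and $\vec a<\vec b<\vec c$ range over increasing tuples of indiscernibles.
\begin{enumerate}
\item (Unboundedness) $t(\vec a)<b_0$.
\item (Remarkability) If $t(\vec a,\vec b)<b_0$, then $t(\vec a,\vec b)=t(\vec a,\vec c)$.
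\item (Well-foundedness) $\calM(\Sigma,\gamma)$ is well-founded for every infinite ordinal $\gamma$.
\end{enumerate}
\end{definition}

This is the usual definition by a well-founded remarkable EM set; see \cite[Chapter 18]{Jech} and \cite{ChengSchindler}.

\subsection{Presentable classes}
We identify a class $A$ of finite sequences of ordinals with its characteristic function, and we put $\frakA_\beta=(\beta,<,A\cut\beta^{<\omega})$. For infinite $\beta$, a \emph{copy} of $\frakA_\beta$ is an isomorphic structure $(\omega,\prec,R)$, where $R\colon\omega^{<\omega}\to2$. A real that computes a copy of $\frakA_\beta$ also computes a copy of $\frakA_\gamma$ for $\omega\le\gamma<\beta$.

\begin{definition}
The class $A$ is \emph{presentable over a real $x$} if every $z\ge_Tx$ computes a copy of $\frakA_\beta$ for every $\beta$ with $\omega\le\beta<\omega_1^z$.
\end{definition}

No uniformity in $z$ or $\beta$ is required. Statement (3) of Theorem~\ref{thm:main} says that $\Sat$ is presentable over some real.

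\section{Tagged forests, Part I}

In this section, we set up a version of Steel forcing and keep track of the tags on which each forcing statement depends. Throughout Sections 3--5, we fix a real $x$ and a class $A$ that is $\Delta_1$-definable from $x$ and presentable over $x$.

\subsection{Conditions and retagging}
Let $\infty$ be a symbol greater than all ordinals, with the convention that $\infty<\infty$.

\begin{definition}
A \emph{condition} is a pair $p=(s,h)$ of functions on a natural number $l$, whose elements we call \emph{nodes}, such that for every $i<l$:
\begin{enumerate}
\item $s(i)\le i$ and $h(i)\in\Ord\cup\{\infty\}$.
\item If $s(i)<i$, then $h(i)<h(s(i))$.
\end{enumerate}
We call $s$ the \emph{forest} of $p$ and $h(i)$ the \emph{tag} of $i$. If $s(i)<i$, then $s(i)$ is the \emph{parent} of $i$. We write $q\le p$ if $q$ extends $p$ in both coordinates.

For an ordinal $\mu$, let $p|\mu$ be the condition obtained from $p$ by changing every tag $\ge\mu$ to $\infty$, and let $P_\mu=\{p\mid p=p|\mu\}$. A class $Q$ of conditions is \emph{$\mu$-invariant} if membership of $p$ in $Q$ depends only on $p|\mu$. It is \emph{open} if it is closed under extensions. We put
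\begin{equation*}
Q^\perp=\{p\mid\text{no $q\le p$ belongs to $Q$}\}.
\end{equation*}
\end{definition}

The class $Q^\perp$ is always open. A $\mu$-invariant class is $\nu$-invariant for every $\nu\ge\mu$, and the $\mu$-invariant classes are closed under unions and intersections.

\begin{lemma}[Retagging, after Steel \cite{Steel}]\label{lem:retag}
Suppose that $p|(\mu+\omega)=p'|(\mu+\omega)$ and $q\le p$. Then there is $q'\le p'$ such that $q'|\mu=q|\mu$ and every new node of $q'$ has an ordinal tag below $\mu+\omega$.

Consequently, if $Q$ is $\mu$-invariant, then $Q^\perp$ is $(\mu+\omega)$-invariant. Moreover, every $p\notin Q^\perp$ has an extension in $Q$ whose new tags are ordinals below $\mu+\omega$.
\end{lemma}
\begin{proof}
Call a node \emph{low} if its tag in $q$ is below $\mu+\omega$, and \emph{high} otherwise. Choose a natural number $N$, greater than every node of $q$, such that $\mu+(N-i)$ exceeds the tags of all low nodes for every node $i$. Let $q'$ have the forest of $q$. Old nodes receive their tags from $p'$, new low nodes keep their tags from $q$, and a new high node $i$ receives the tag $\mu+(N-i)$.

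Low nodes have the same tag in $q$ and $q'$, and high nodes have tags $\ge\mu$ in both. It remains to check that $q'$ is a condition. Let $i$ be a new node with parent $j$. If $j$ is low, then so is $i$, and neither tag has changed. If $j$ is high, then its tag in $q'$ is at least $\mu+(N-j)$, whereas the tag of $i$ is either a low tag or $\mu+(N-i)$. Both are smaller.

The invariance of $Q^\perp$ follows at once. For the last assertion, take $p'=p$.
\end{proof}

\subsection{Naming ordinals}
Fix an index $e$ of an oracle machine, which we view as attempting to compute a structure $(\omega,\prec,R)$. Let $[m\prec n]$ be the class of conditions $(s,h)$ such that machine $e$ with oracle $x\oplus s$ answers that $m\prec n$ without querying $s$ outside its domain. Define $[R(\vec n)=v]$ for $v<2$ in the same way. These classes are open and $0$-invariant, and $[R(\vec n)=0]$ is disjoint from $[R(\vec n)=1]$.

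The following classes compare the position of $n$ in $\prec$ with an ordinal $\beta$. We suppress their dependence on $e$.

\begin{definition}
By recursion on $\beta$, define for all $n<\omega$:
\begin{align*}
\Lt(n,\beta)&=\textstyle\bigcup_{\gamma<\beta}\Le(n,\gamma),\\
\Gt(n,\beta)&=\textstyle\bigcup_{m<\omega}\bigl([m\prec n]\cap\Lt(m,\beta)^\perp\bigr),\\
\Le(n,\beta)&=\Gt(n,\beta)^\perp,\\
\Eq(n,\beta)&=\Le(n,\beta)\cap\Lt(n,\beta)^\perp.
\end{align*}
For tuples of equal length, put $\Eq(\vec n,\vec\beta)=\bigcap_j\Eq(n_j,\beta_j)$.
\end{definition}

Write $\beta^*=(\omega\cdot2)\cdot\beta$. If $\xi$ is an epsilon number, then $\xi^*=\xi$, and $\beta^*+\omega\cdot4<\xi$ for all $\beta<\xi$.

\begin{lemma}\label{lem:invariance}
These classes are open, and they are $\Delta_1$-definable from $x$ uniformly in $e$, $n$, and $\beta$. The class $\Lt(n,\beta)$ is $\beta^*$-invariant, $\Gt(n,\beta)$ is $(\beta^*+\omega)$-invariant, and $\Le(n,\beta)$ and $\Eq(n,\beta)$ are $(\beta^*+\omega\cdot2)$-invariant.
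\end{lemma}
\begin{proof}
Openness is clear. The invariance follows from Lemma~\ref{lem:retag} by induction on $\beta$, because $\gamma^*+\omega\cdot2=(\gamma+1)^*\le\beta^*$ for $\gamma<\beta$.

To carry out the recursion in $\sfT$, define only the sets $\Le(n,\beta)\cap P_{(\beta+1)^*}$. At stage $\beta$, restrict the quantifiers over extensions to $P_{(\beta+1)^*}$, and read $p\in\Le(n,\gamma)$ as $p|(\gamma+1)^*\in\Le(n,\gamma)$. This is a $\Sigma_1$-recursion. By the last assertion of Lemma~\ref{lem:retag}, the resulting $\Delta_1$ classes satisfy the displayed equations.
\end{proof}

\subsection{Correct conditions}
Next we single out the conditions below which machine $e$ agrees with $A$.

\begin{definition}
A condition $p$ is \emph{correct at $\beta$} if the following hold for every $q\le p$.
\begin{itemize}
\item[(C1)] For some $n$, the condition $q$ has an extension in $\Eq(n,\beta)$.
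\item[(C2)] If $q\in\Eq(\vec n,\vec\beta)$ and all entries of $\vec\beta$ are at most $\beta$, then $q$ has an extension in $[R(\vec n)=A(\vec\beta)]$.
\end{itemize}
It is \emph{correct below $\sigma$} if it is correct at every $\beta<\sigma$, and \emph{correct} if it is correct at every ordinal.
\end{definition}

Thus $p$ is correct at $\beta$ if and only if $p\in\Err(\beta)^\perp$, where
\begin{equation*}
\Err(\beta)=\Bigl(\bigcup_n\Eq(n,\beta)\Bigr)^{\perp}\cup\bigcup_{\vec n,\ \vec\beta\le\beta}\Bigl(\Eq(\vec n,\vec\beta)\cap[R(\vec n)=A(\vec\beta)]^\perp\Bigr).
\end{equation*}
By Lemmas~\ref{lem:retag} and~\ref{lem:invariance}, correctness at $\beta$ is open, $(\beta^*+\omega\cdot4)$-invariant, and uniformly $\Delta_1$ in $x$. Hence correctness is a $\Pi_1$ property, and correctness below an epsilon number $\sigma$ is $\sigma$-invariant.

The next proposition is the only place where we use presentability.

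\begin{proposition}\label{prop:correct}
For every epsilon number $\sigma$, there are an index $e$ and a condition $p\in P_\sigma$ that is correct below $\sigma$ with respect to $e$.
\end{proposition}
\begin{proof}
Consider the classes $\Lt(n,\beta)$ and $\Gt(n,\beta)$ for $n<\omega$ and $\beta<\sigma$, and the class $B=\bigcup_{\beta<\sigma}\Err(\beta)$, for all indices $e$. These are countably many open $\sigma$-invariant classes. For each such class $Q$, Lemma~\ref{lem:retag} shows that every member of $P_{\sigma+\omega}$ has an extension in $P_{\sigma+\omega}\cap(Q\cup Q^\perp)$.

We can therefore choose a descending $\omega$-sequence $G$ in $P_{\sigma+\omega}$, starting with a single node tagged $\sigma$, such that:
\begin{enumerate}
\item $G$ meets $Q\cup Q^\perp$ for each of the listed classes $Q$.
\item Every node with an ordinal tag $\beta$ eventually receives a child tagged $\gamma$, for each $\gamma<\beta$.
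\end{enumerate}
Note that $G$ cannot meet both $Q$ and $Q^\perp$ for any open class $Q$.

Let $g\in\omega^\omega$ be the union of the forests in $G$. The first node and its descendants form a $g$-recursive well-founded tree. By (2), the rank of each of its nodes equals the tag. Hence $\sigma<\omega_1^{x\oplus g}$. By presentability, some machine $e$ with oracle $x\oplus g$ computes a copy $(\omega,\prec,R)$ of $\frakA_\sigma$. Fix this $e$, and let $|n|<\sigma$ be the position of $n$ in $\prec$.

We claim that for $\beta<\sigma$,
\begin{equation*}
|n|\le\beta\iff\text{$G$ meets $\Le(n,\beta)$}.
\end{equation*}
Assume the claim for all $\gamma<\beta$. Then $|m|<\beta$ if and only if $G$ meets $\Lt(m,\beta)$. By (1), it follows that $|m|\ge\beta$ if and only if $G$ meets $\Lt(m,\beta)^\perp$. Also, $m\prec n$ if and only if $G$ meets $[m\prec n]$. Thus $G$ meets $\Gt(n,\beta)$ exactly when some $m\prec n$ has $|m|\ge\beta$, that is, when $|n|>\beta$. Applying (1) once more proves the claim.

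It follows that $|n|=\beta$ if and only if $G$ meets $\Eq(n,\beta)$. Every $\beta<\sigma$ is of the form $|n|$, so $G$ misses $(\bigcup_n\Eq(n,\beta))^\perp$. If $G$ meets $\Eq(\vec n,\vec\beta)$ with $\vec\beta<\sigma$, then $R(\vec n)=A(\vec\beta)$, so $G$ meets $[R(\vec n)=A(\vec\beta)]$. Therefore $G$ misses $B$.

By (1), some $q$ in $G$ belongs to $B^\perp$, which means that $q$ is correct below $\sigma$. By $\sigma$-invariance, so is $p=q|\sigma$.
\end{proof}

\section{Tagged forests, Part II}

In this section, we describe the class $\Eq(n,\xi)$ by a formula in which $\xi$ occurs only as a bound on quantifiers. For this purpose we adjoin formal tags $\Omega+\delta$ for $\delta<\omega\cdot3$. They are ordered according to $\delta$, and they lie above all ordinals and below $\infty$. We code them by hereditarily finite sets that are not ordinals.

\begin{definition}
A \emph{template} is defined like a condition, except that it may also use the formal tags. Extension of templates is defined as before. A template $q$ is \emph{below $\xi$} if all its ordinal tags are less than $\xi$. In that case:
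\begin{enumerate}
\item $q[\xi]$ is the condition obtained by changing each tag $\Omega+\delta$ to $\xi+\delta$.
\item $q^\infty$ is the condition obtained by changing each tag $\Omega+\delta$ to $\infty$.
\end{enumerate}
\end{definition}

The map $q\mapsto q[\xi]$ is an order isomorphism from the templates below $\xi$ onto $P_{\xi+\omega\cdot3}$. Moreover, $q[\xi]|\xi=q^\infty$, and the right side does not depend on $\xi$.

\begin{definition}
For a template $q$ and $n<\omega$, let $\Theta(q,n)$ be the conjunction of the following statements.
\begin{itemize}
\item[(T1)] There are no template $r\le q$ and ordinal $\gamma$ with $r^\infty\in\Le(n,\gamma)$.
\item[(T2)] For every $m$ and every template $r\le q$ with $r^\infty\in[m\prec n]$, there are a template $r'\le r$ and an ordinal $\gamma$ with $(r')^\infty\in\Le(m,\gamma)$.
\end{itemize}
If $q$ is below $\xi$, let $\Theta_\xi(q,n)$ be the same statement with $r$ and $r'$ restricted to templates below $\xi$ and with $\gamma$ restricted to $\xi$.
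\end{definition}

By Lemma~\ref{lem:invariance}, $\Theta$ is a $\Pi_2$ formula with parameter $x$, and $\Theta_\xi$ is $\Delta_1$ in $x$ and $\xi$.

\begin{lemma}[Instantiation lemma]\label{lem:instantiate}
Let $\xi$ be an epsilon number and let $q$ be a template below $\xi$. Then
\begin{equation*}
q[\xi]\in\Eq(n,\xi)\iff\Theta_\xi(q,n).
\end{equation*}
\end{lemma}
\begin{proof}
Since $\xi^*=\xi$, the classes $\Lt(m,\xi)$ are $\xi$-invariant and $\Gt(n,\xi)$ is $(\xi+\omega)$-invariant. By Lemma~\ref{lem:retag}, if a member of $P_{\xi+\omega\cdot3}$ has an extension in one of these classes, then it has such an extension within $P_{\xi+\omega\cdot3}$. Hence every quantifier over extensions below may be restricted to the conditions $r[\xi]$, where $r$ is a template below $\xi$.

For such $r$, the $\xi$-invariance gives
\begin{equation*}
r[\xi]\in\Lt(m,\xi)\iff\exists\gamma<\xi\ \bigl(r^\infty\in\Le(m,\gamma)\bigr).
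\end{equation*}
Also, $r[\xi]\in[m\prec n]$ if and only if $r^\infty\in[m\prec n]$. Thus $q[\xi]\in\Lt(n,\xi)^\perp$ is equivalent to the restriction of (T1) to $\xi$, and $q[\xi]\in\Gt(n,\xi)^\perp$ is equivalent to the restriction of (T2) to $\xi$.
\end{proof}

\section{Indiscernibility theorem}

We can now construct the indiscernibles. A template found at one sufficiently reflecting ordinal names every member of a closed unbounded class. To name several ordinals at once, we start with the largest. Seen from a smaller ordinal, the large tags already used are indistinguishable from $\infty$. So we change them to $\infty$ and look for the next template.

\begin{theorem}[Indiscernibility]\label{thm:indisc}
Let $A$ be a class of finite sequences of ordinals that is $\Delta_1$-definable from a real $x$ and presentable over $x$. Then there is a closed unbounded class $E$ of epsilon numbers, $\Delta_1$-definable from a set parameter, such that
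\begin{equation*}
A(\vec a,\vec\xi\,)=A(\vec a,\vec\eta\,)
\end{equation*}
whenever $\vec\xi$ and $\vec\eta$ are increasing tuples from $E$ of the same length and $\vec a$ is a tuple of ordinals below all their entries.
\end{theorem}
\begin{proof}
Choose a transitive $M\prec_{\Sigma_2}V$ with $x\in M$, and put $\sigma=M\cap\Ord$. Then $\sigma$ is an epsilon number. The conditions in $M$ are the members of $P_\sigma$, and the templates in $M$ are the templates below $\sigma$. Our $\Delta_1$ relations are absolute for $M$, so elementarity gives the following for every index $e$.
\begin{itemize}
\item[(a)] If $p\in P_\sigma$ is correct below $\sigma$, then $p$ is correct.
\item[(b)] If $q$ is a template below $\sigma$, then $\Theta_\sigma(q,n)$ is equivalent to $\Theta(q,n)$.
\end{itemize}
By Proposition~\ref{prop:correct} and (a), we can fix an index $e$ and a correct $p_0\in P_\sigma$.

\smallskip
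\emph{Step 1: the templates.} We construct correct conditions $p_i\in P_\sigma$, templates $q_i$ below $\sigma$, and numbers $n_i$, for $i<\omega$, such that:
\begin{enumerate}
\item $q_i\le p_i$, and no new node of $q_i$ is tagged $\infty$.
\item $\Theta(q_i,n_i)$ holds.
\item $p_{i+1}=q_i^\infty$.
\end{enumerate}

Suppose that $p_i$ is given. Since $p_i$ is correct at $\sigma$, clause (C1) provides a number $n_i$ and an extension of $p_i$ in $\Eq(n_i,\sigma)$. This class is $(\sigma+\omega\cdot2)$-invariant. By Lemma~\ref{lem:retag}, we may assume that the new tags of the extension are ordinals below $\sigma+\omega\cdot3$. The extension then has the form $q_i[\sigma]$ for a template $q_i$ satisfying (1). Lemma~\ref{lem:instantiate} and (b) give (2).

The condition $q_i[\sigma]$ is correct because it extends $p_i$. Hence $q_i^\infty=q_i[\sigma]|\sigma$ is correct below $\sigma$, and so it is correct by (a). We take it as $p_{i+1}$.

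At each stage we choose the first suitable pair $(q_i,n_i)$ in a fixed enumeration of the countable set of candidates. Thus the sequence exists as a set.

\smallskip
\emph{Step 2: the class $E$.} Let $E$ consist of the epsilon numbers $\xi\ge\sigma$ such that $\Theta_\xi(q_i,n_i)$ holds for every $i$. This is a $\Delta_1$ class. It is closed, since templates are finite and the restrictions of (T1) and (T2) are preserved by increasing unions.

If $N\prec_{\Sigma_2}V$ is transitive and contains $M$, then every $\Theta(q_i,n_i)$ holds in $N$. Hence $N\cap\Ord\in E$, and so $E$ is unbounded. By Lemma~\ref{lem:instantiate},
\begin{equation}\label{eq:names}
q_i[\xi]\in\Eq(n_i,\xi)\qquad\text{for all $i<\omega$ and $\xi\in E$.}
\end{equation}

\smallskip
\emph{Step 3: stacking the templates.} Let $k\ge1$, and let $\vec\xi$ be an increasing $k$-tuple from $E$. We index it from the top, so that $\vec\xi=(\xi_{k-1},\dots,\xi_0)$ and $\xi_0$ is the largest entry. Put $\vec n=(n_{k-1},\dots,n_0)$.

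For $i<k$, define a tagging $r_i$ of the forest of $q_i$ as follows. The nodes of $p_0$ keep their tags. A node added in passing from $p_j$ to $q_j$, where $j\le i$, receives its tag from $q_j[\xi_j]$.

The taggings $r_i$ and $q_i[\xi_i]$ differ only at nodes that were added with a formal tag at some stage $j<i$. Such a node has the tag $\infty$ in $q_i[\xi_i]$, and its tag in $r_i$ is at least $\xi_j>\xi_i+\omega\cdot3$. By (1), the nodes added at stage $i$ have tags below $\xi_i+\omega\cdot3$. Their tags are therefore still smaller than those of their parents in $r_i$. It follows by induction on $i$ that each $r_i$ is a condition, and that
\begin{equation*}
r_{k-1}\le\dots\le r_0\le p_0,\qquad r_i|(\xi_i+\omega\cdot3)=q_i[\xi_i].
\end{equation*}

By \eqref{eq:names} and Lemma~\ref{lem:invariance}, we have $r_i\in\Eq(n_i,\xi_i)$. Put $r(\vec\xi\,)=r_{k-1}$. By openness,
\begin{equation}\label{eq:stack}
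r(\vec\xi\,)\text{ is correct and belongs to }\Eq(\vec n,\vec\xi\,).
\end{equation}
Furthermore, $r(\vec\xi\,)|\mu=p_k$ whenever $\sigma\le\mu\le\xi_{k-1}$.

\smallskip
\emph{Step 4: indiscernibility.} Let $\vec\xi$ and $\vec\eta$ be increasing $k$-tuples from $E$, let $\mu$ be the least of their entries, and let $\vec a<\mu$. Then $r(\vec\xi\,)|\mu=p_k=r(\vec\eta\,)|\mu$.

Starting from \eqref{eq:stack}, apply (C1) once for each entry of $\vec a$, and then apply (C2). We obtain a tuple $\vec m$ and an extension of $r(\vec\xi\,)$ in the class
\begin{equation*}
Q=\Eq(\vec m,\vec a)\cap[R(\vec m,\vec n)=A(\vec a,\vec\xi\,)].
\end{equation*}
Since $\mu$ is an epsilon number, $Q$ is $\nu$-invariant for some $\nu$ with $\nu+\omega<\mu$. By Lemma~\ref{lem:retag}, the condition $r(\vec\eta\,)$ also has an extension $t\in Q$.

By \eqref{eq:stack} for $\vec\eta$, the condition $t$ is correct and belongs to $\Eq(\vec m,\vec a)\cap\Eq(\vec n,\vec\eta\,)$. By (C2), it has an extension in $[R(\vec m,\vec n)=A(\vec a,\vec\eta\,)]$. This extension still belongs to $Q$. Since machine $e$ gives at most one answer, $A(\vec a,\vec\xi\,)=A(\vec a,\vec\eta\,)$.
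\end{proof}

\begin{remark}
Statement (a) needs only $M\prec_{\Sigma_1}V$. We need $\Sigma_2$-elementarity to carry (T2) beyond $\sigma$, and this is why $\PCA$ appears in Theorem~\ref{thm:main}.
\end{remark}

\section{Consequences of the indiscernibility theorem}

We now take $A=\Sat$, which is $\Delta_1$-definable without parameters. The first proposition is a variant of the opening step of Harrington's proof \cite{Harrington}.

\begin{proposition}\label{prop:TD}
Lightface $\Sigma^1_1$ Turing determinacy implies that $\Sat$ is presentable over some real.
\end{proposition}
\begin{proof}
Let $S$ be the set of reals $z$ that compute a copy of $\frakA_\beta$ whenever $\omega\le\beta<\omega_1^z$. It is closed under Turing equivalence.

Let $\chi(w,y)$ say that there are a coded $L$-hierarchy along the linear order $w$, with satisfaction relations for its levels, and an isomorphism of $y$ with the resulting expansion of $w$. This is a $\Sigma^1_1$ formula. If $w$ is a well-order of infinite type $\beta$, then $\chi(w,y)$ holds exactly when $y$ is a copy of $\frakA_\beta$. Now $z\in S$ if and only if every infinite $z$-recursive linear order $w$ is ill-founded or satisfies $\chi(w,y)$ for some $y\le_Tz$. Thus $S$ is $\Sigma^1_1$.

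It remains to show that $S$ meets every cone. Given a real $u$, consider the reals $z\ge_Tu$ that compute a copy of $\frakA_\beta$ whenever $\omega\le\beta<\omega_1^u$. They form a $\Sigma^1_1(u)$ set. The set is non-empty, since it contains the join of $u$ with a copy of $\frakA_{\omega_1^u}$. By Gandy's basis theorem \cite{Sacks}, it has a member $z$ with $\omega_1^z=\omega_1^u$, and this $z$ belongs to $S$.

Hence $S$ contains a cone, and $\Sat$ is presentable over its base.
\end{proof}

\begin{proposition}\label{prop:sharp}
If $\Sat$ is presentable over some real, then $0^\sharp$ exists.
\end{proposition}
\begin{proof}
Let $E$ be given by Theorem~\ref{thm:indisc}, and let $\xi<\eta$ be members of $E$. The case of tuples of length one shows that $L_\xi$ and $L_\eta$ satisfy the same formulas with ordinal parameters below $\xi$. Every element of $L_\xi$ has a definition from such parameters that is absolute between the two structures. Hence $L_\xi\prec L_\eta$. Since also $L_\xi\in L_\eta$, both structures satisfy $\ZFC^-+V{=}L$.

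Let $\Sigma$ consist of the sentences $\phi(c_0,\dots,c_{k-1})$ such that $L_\eta\vDash\phi(\vec\xi\,)$ for some, equivalently every, increasing tuple $(\vec\xi,\eta)$ from $E$. This is an EM set. It is unbounded because the structures $L_\xi$ for $\xi\in E$ form an elementary chain.

For remarkability, let $\vec\xi<\vec\zeta<\vec\zeta'<\eta$ come from $E$, and suppose that $L_\eta\vDash t(\vec\xi,\vec\zeta)=a$ with $a<\zeta_0$. Apply Theorem~\ref{thm:indisc} to the tuples $(\vec\zeta,\eta)$ and $(\vec\zeta',\eta)$, with $\vec\xi$ and $a$ among the lower parameters. We obtain $L_\eta\vDash t(\vec\xi,\vec\zeta')=a$.

Finally, let $\gamma$ be an infinite ordinal. Since $E$ is unbounded and $\Delta_1$, a $\Sigma_1$-recursion gives $\eta\in E$ such that $E\cap\eta$ has order type $\gamma$. Then $\calM(\Sigma,\gamma)$ is isomorphic to the Skolem hull of $E\cap\eta$ in $L_\eta$, so it is well-founded.
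\end{proof}

The converse direction is Martin's argument \cite{Martin70}. We check that it needs no uncountable ordinal.

\begin{proposition}[Martin]\label{prop:martin}
If $0^\sharp$ exists, then every lightface $\Sigma^1_1$ game is determined.
\end{proposition}
\begin{proof}
Let $\Sigma$ witness that $0^\sharp$ exists. Call the player with the $\Pi^1_1$ winning condition Player I; it does not matter who moves first. There is a recursive assignment of a linear order on $n$ to each position after $n$ rounds, increasing along plays, such that I wins exactly when the union of these orders is a well-order.

In the auxiliary game $G_\kappa$, Player I must also assign an ordinal below $\kappa$ to the new point after each round, so that the assignment remains order-preserving. He loses if he cannot do so. The theory $\ZFC^-+V{=}L$ proves that either I has a strategy to continue forever, or II has a strategy together with an ordinal ranking of the positions consistent with it that decreases in each round. The set $\Sigma$ decides which alternative holds when $\kappa$ is an indiscernible.

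In the first case, take such a strategy in the well-founded model $\calM(\Sigma,\omega)$ and omit its ordinal moves. The result wins the original game for I.

In the second case, consider the $<_L$-least strategy and ranking for II in $G_\kappa$. Suppose that the ordinals played so far are indiscernibles below $\kappa$. Then the next move of II depends only on the integer moves, which determine the relative order of these ordinals, and it can be read from $\Sigma$. This defines a strategy for II in the original game.

Suppose that a play following this strategy produced a well-order of type $\gamma$. Map that well-order onto the first $\gamma$ indiscernibles of $\calM(\Sigma,\gamma+\omega)$, and let $\kappa$ be the next indiscernible. The ranks of the successive positions of $G_\kappa$ then form an infinite descending sequence in a well-founded model, which is impossible.
\end{proof}

We next express $0^\sharp$ as a dilator, using the Ehrenfeucht--Mostowski functor.

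\begin{proposition}\label{prop:dilator}
Statement \textup{(4)} of Theorem~\ref{thm:main} implies \textup{(5)}, and \textup{(5)} implies \textup{(3)}.
\end{proposition}
\begin{proof}
Let $\Sigma$ witness (4), and let $D(X)$ be the ordinals of $\calM(\Sigma,\omega\cdot(1+X))$. The index order consists of an initial block of type $\omega$ followed by one such block for each element of $X$. Clearly $D$ is a functor that preserves well-orders, and $D(\alpha)\ge\alpha$. The model for $\alpha$ collapses to $L_{D(\alpha)}$, and each $D(f)$ is the restriction of an elementary embedding. So $D(f)$ preserves $\Sat$ and its complement.

We must define supports. Call an argument place of a Skolem term \emph{idle} if changing the indiscernible in that place, while keeping the arguments increasing, does not change the value. Suppose that $t(\vec a)=t'(\vec b)$ and that $a_j$ does not occur in $\vec b$. After passing to a dense index order, we can move $a_j$ slightly without affecting the equation, so its place is idle. Arguments in idle places of $t'$ can be moved away from $\vec a$. It follows that the set of indiscernibles in non-idle places depends only on the value of the term.

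Let the support of this value consist of the elements of $X$ whose blocks meet that set. This assignment is natural. An argument in any other non-initial block is idle. Working from left to right, we can move each such argument into the nearest earlier block that is initial or belongs to the support. This proves the support condition, and hence (5).

Now let $D$ be any dilator as in (5). Let $x$ code $D$ together with the restrictions of $\Sat$ to the orders $D(n)$ for $n<\omega$. Suppose that $z\ge_Tx$ computes a well-order $w$ of infinite type $\beta$. Then $z$ computes $D(w)$. A finite tuple from $D(w)$ lies in the range of $D(f)$, where $f\colon n\to w$ enumerates the union of its supports. It satisfies $\Sat$ if and only if its preimage in $D(n)$ does. Thus $z$ computes a copy of $\frakA_{D(\beta)}$, and hence a copy of $\frakA_\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
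We first argue in $\sfT$. The implication from (1) to (2) is Martin's cone argument \cite{Martin68}: if $\tau$ is a winning strategy and $z\ge_T\tau$, then playing $z$ against $\tau$ produces a play of the same degree as $z$. Propositions~\ref{prop:TD}, \ref{prop:sharp}, and~\ref{prop:martin} give $(2)\Rightarrow(3)\Rightarrow(4)\Rightarrow(1)$. Proposition~\ref{prop:dilator} gives $(4)\Rightarrow(5)\Rightarrow(3)$.

Statements (3), (4), and (5) are $\Sigma^1_3$, and so is each instance of (1) and of (2). In every implication above, an instance of the conclusion was derived from a single instance of the hypothesis. The assertion that these instancewise implications hold is $\Pi^1_4$. By Proposition~\ref{prop:conservation}, it is provable in $\PCA$.
\end{proof}

All of the above relativizes to a real $u$, with $L[u]$, $\Sigma^1_1(u)$, and $u^\sharp$ in place of $L$, $\Sigma^1_1$, and $0^\sharp$. The theorem also shows that Harrington's principle loses information that Turing determinacy retains.

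\begin{corollary}
If $\ZFC$ is consistent, then $\sfZ_2+\HP$ does not prove lightface $\Sigma^1_1$ Turing determinacy. If $\ZFC$ with a remarkable cardinal is consistent, then neither does $\sfZ_3+\HP$.
\end{corollary}
\begin{proof}
By \cite{ChengSchindler}, under the respective assumptions these theories do not prove that $0^\sharp$ exists. Apply Theorem~\ref{thm:main}.
\end{proof}

We close by returning to Girard's boundedness theorem. The version proved in \cite{Jeon} bounds $\Sigma_1$ functions by recursive dilators on successor admissibles below the least parameter-free $\Sigma^1_1$-reflecting ordinal. Recursive dilators cannot do this on all admissibles, since none of them bounds the next-admissible function. Under determinacy, one non-recursive dilator suffices. In $\ZFC$ this is a familiar consequence of $0^\sharp$, and what is new here is the base theory.

\begin{corollary}[$\PCA$]
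Assume lightface $\Sigma^1_1$ Turing determinacy. Then there is a countable dilator $F$ with the following property. If $\kappa$ is admissible and $f\colon\kappa\to\kappa$ is $\Sigma_1$-definable over $L_\kappa$ with parameters in $L_\beta$, then $f(\xi)<F(\xi)$ whenever $\beta\le\xi<\kappa$.
\end{corollary}
\begin{proof}
The conclusion is $\Sigma^1_3$, so by Theorem~\ref{thm:main} and Proposition~\ref{prop:conservation} it suffices to derive it from $0^\sharp$ in $\sfT$. Let $D$ be the dilator constructed in Proposition~\ref{prop:dilator}, and put $F(X)=D(X+1)$.

For $\alpha\le\alpha'$, the order $\omega\cdot(1+\alpha)$ is an initial segment of $\omega\cdot(1+\alpha')$ with no last element. By unboundedness and remarkability, the ordinals of the smaller model form an initial segment of those of the larger one. Thus $L_{D(\alpha)}\prec L_{D(\alpha')}$, and so $L_{D(\alpha)}\prec_{\Sigma_1}L$ for every $\alpha$.

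Let $\beta\le\xi<\kappa$. If $\kappa\le F(\xi)$, there is nothing to prove. Otherwise $L_{F(\xi)}\prec_{\Sigma_1}L_\kappa$, and $L_{F(\xi)}$ contains $\xi$ and the parameters of $f$. Hence it contains $f(\xi)$.
\end{proof}

\end{document}
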